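\documentclass[12pt,leqno,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\sc Remark}
\newtheorem{example}[theorem]{\sc Example}
\renewcommand{\labelenumi}{{\rm(\alph{enumi})}}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\e}{\varepsilon}
\newcommand{\m}{\setminus}

\begin{document}

\title[Images of map germs and rational connectedness]{Images of holomorphic map germs,\\ and rational connectedness}
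\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The image of a holomorphic map germ $(\bC^n,0)\to(\bC^p,0)$ need not be a set germ. We determine all the set germs which do occur as images. They are the irreducible analytic germs whose resolution has a rationally chain connected fibre, and each of them is the image of a smooth germ of its own dimension. In particular every klt singularity, and the cone over every rationally connected manifold, can be parametrised by convergent power series.
\end{abstract}

\maketitle

\section{Introduction}

A non-constant holomorphic map germ defined on $(\bC,0)$ has an irreducible curve germ as its image, and by Puiseux's theorem every irreducible curve germ arises in this way. For holomorphic map germs $(\bC^n,0)\to(\bC^p,0)$ with arbitrary $n$, both halves of this statement break down:

\medskip

(I). A map germ may have no image in the sense of set germs.

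(II). An irreducible analytic germ may be the image of no map germ.

\medskip

The standard example for (I) is $(x,y)\mapsto(x,xy)$, which sends small balls of different radii to sets with different germs at the origin. An example for (II) is the cone $\{x^3+y^3+z^3=0\}$. A non-zero map germ from $(\bC^n,0)$ to this cone induces a meromorphic map to an elliptic curve. Such a map is holomorphic, so a small ball is sent into a thin conical neighbourhood of a single line.

This leads to the question: \emph{which set germs are images of holomorphic map germs?}

Phenomenon (I) was studied by Joi\c{t}a and Tib\u{a}r in \cite{JT1}, where it appears as the first obstruction to the existence of a local fibration, and further in \cite{JT2,JT3}. They showed that a well-defined image in $\bC^2$ is either an irreducible curve or the whole target. They also proved Huckleberry's conjecture \cite{Hu} on locally open maps, by means of a criterion in terms of curves. Phenomenon (II) was settled for surfaces by Col\c{t}oiu and Joi\c{t}a \cite{CJ}: an irreducible surface germ is the image of a smooth germ, and then of $(\bC^2,0)$, if and only if all the exceptional curves of its resolution are rational. To our knowledge no characterisation was available in dimension $\ge 3$.

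A new difficulty appears in these dimensions, already for the cone over a projective manifold $V$. A parametrisation by homogeneous polynomials would make $V$ unirational, whereas a parametrisation by power series only forces $V$ to be rationally connected. For curves the two properties coincide. In general unirationality is very hard to establish, even for Fano hypersurfaces. We show that the weaker property is the right one. Our main result, Theorem \ref{t:main}, reads:

\smallskip
\emph{A set germ is the image of a non-constant holomorphic map germ with smooth source if and only if it is an irreducible analytic germ of dimension $d\ge1$ whose resolution has a rationally chain connected fibre over the origin. It is then the image of $(\bC^d,0)$.}
\smallskip

In Sections \ref{s:images} and \ref{s:fibre} we prove the necessity of these conditions, and we show that the source can always be cut down to the dimension of the image.

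Sections \ref{s:glue} and \ref{s:exist} contain the construction. Its key step is Proposition \ref{p:glue}, which merges a whole algebraic family of deformations of an arc into one map with smooth source, whatever the birational type of the parameter variety. The idea of working with all the conjugates of a curve at once comes from Koll\'ar's smoothing of combs over local fields \cite{Ko}, see also \cite{KMM1}. We use moreover Tougeron's implicit function theorem \cite{To}, and Drinfeld's way \cite{Dr} of producing the finite dimensional models of Grinberg and Kazhdan \cite{GK}. The applications to klt singularities and to cones are given in \S\ref{ss:cor}.

\section{Set germs which are images}\label{s:images}

All analytic spaces are complex and reduced, and all map germs are holomorphic.

\begin{definition}\label{d:image}
Following \cite{JT1}, the image of $F:(\bC^n,0)\to(\bC^p,0)$ is \emph{well-defined} if the germ at $0$ of $F(B_\e)$ does not depend on the radius of the small open ball $B_\e$. This germ is then called the image of $F$.

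Let $(Y,0)$ be an analytic germ. We call $F:(\bC^n,0)\to(Y,0)$ a \emph{parametrisation} if $F(U)$ is a neighbourhood of $0$ in $Y$, for every small neighbourhood $U$ of $0$.
\end{definition}

A parametrisation of $(Y,0)$ has the well-defined image $(Y,0)$. The converse follows from the semi-proper mapping theorem \cite{Ku}, \cite[Ch.~5]{Wh}: if $F:X\to X'$ is holomorphic, and if for every compact $K'\subset X'$ there is a compact $K\subset X$ with $F(K)=F(X)\cap K'$, then $F(X)$ is analytic in $X'$.

\begin{proposition}\label{p:analytic}
If the image $(Y,0)$ of $F:(\bC^n,0)\to(\bC^p,0)$ is well-defined, then it is an irreducible analytic germ, and $F$ is a parametrisation of it.
\end{proposition}

\begin{proof}
Take $\e'<\e$ small, and an open ball $D\subset\bC^p$ at $0$ with $F(B_{\e'})\cap D=F(B_\e)\cap D$. The map $F:B_\e\cap F^{-1}(D)\to D$ is semi-proper, since one may take $K=\overline B_{\e'}\cap F^{-1}(K')$. Thus $Y$ is analytic, and $F$ is a parametrisation by definition. As $(\bC^n,0)$ is irreducible, $F$ takes its values in one component of $(Y,0)$, which must then be the whole germ.
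\end{proof}

We say that an irreducible curve germ $(C,0)\subset(Y,0)$ \emph{lifts} if $0$ lies in the closure of $F^{-1}(C\m\{0\})$. The next criterion is the one used in \cite{JT2}, and we recall its proof.

\begin{lemma}[\cite{JT2}]\label{l:curves}
A map germ $F:(\bC^n,0)\to(Y,0)$ is a parametrisation if and only if every irreducible curve germ in $(Y,0)$ lifts.
\end{lemma}

\begin{proof}
The condition is clearly necessary. If $F$ is not a parametrisation, then $0$ is in the closure of the subanalytic set $Y\m F(B_\e)$, for some $\e$. This set contains a real analytic half-arc ending at $0$, whose complexification is an irreducible curve germ $C\subset Y$. A non-constant map germ to an irreducible curve germ is open at the origin. Therefore $C$ does not lift.
\end{proof}

The restriction of a parametrisation to a general hyperplane need not be a parametrisation, as $(x,y,z)\mapsto(xy,xz)$ shows. Hypersurfaces of high degree behave better.

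\begin{proposition}\label{p:cut}
If an irreducible germ $(Y,0)$ of dimension $d\ge1$ has a parametrisation, then it has one with source $(\bC^d,0)$.
\end{proposition}

\begin{proof}
Let $F:(\bC^n,0)\to(Y,0)$ be a parametrisation. Then $n\ge d$. If $n>d$, we find a smooth hypersurface germ $H$ such that $F_{|H}$ is a parametrisation, and we conclude by induction.

Fix a small closed ball $\overline B$. The non-empty fibres of $F_{|\overline B}$ form a globally subanalytic family of compact sets. By \cite{vdD,LS}, the Hausdorff limits of sequences of members of such a family form again a globally subanalytic family, say $(K_\lambda)_{\lambda\in\Lambda}$.

Let $C\subset Y$ be an irreducible curve germ, and let $A$ be the union of those components of the germ $F^{-1}(C)$ which are not contained in $F^{-1}(0)$. It is non-empty since $C$ lifts. Its components have dimension $\ge2$, because the fibres of $F$ have dimension $\ge n-d$ at every point. Let $K$ be a Hausdorff limit of fibres over points of $C\m\{0\}$ tending to $0$. The map $A\to C$ is open at every point of $A\cap F^{-1}(0)$, hence
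\[
(K,0)=(A\cap F^{-1}(0),0),\qquad \dim_0K=\dim_0A-1\ge1 .
\]
Suppose that a hypersurface germ $H$ through $0$ satisfies
\begin{equation}\label{eq:H}
\dim_0(K\cap H)<\dim_0K .
\end{equation}
Since $\dim_0(A\cap H)\ge\dim_0K$, the germ $A\cap H$ is not contained in $F^{-1}(0)$. Thus $C$ lifts for $F_{|H}$.

It remains to obtain \eqref{eq:H} for all $C$ at once. Let $V_k$ be the space of polynomials of degree $\le k$ which vanish at $0$. Let $\Sigma_\lambda\subset V_k$ consist of those $h$ for which $K_\lambda\cap\{h=0\}$ and $K_\lambda$ have the same real dimension at $0$. The $\Sigma_\lambda$ form a globally subanalytic family. If $(K_\lambda,0)$ is a complex analytic germ of positive dimension, then $\Sigma_\lambda$ is a finite union of complex linear subspaces. Each has codimension $\ge k$, since on a given component the powers $x_i,\dots,x_i^k$ of some coordinate are linearly independent.

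Let $\Lambda'\subset\Lambda$ be the globally subanalytic set where $\Sigma_\lambda$ has real codimension $\ge 2k$. For $2k>\dim\Lambda$, the union of the $\Sigma_\lambda$ over $\lambda\in\Lambda'$ is nowhere dense in $V_k$. We choose $h$ outside this union with $dh(0)\ne0$. By Lemma \ref{l:curves}, the hypersurface $H=\{h=0\}$ has the required property.
\end{proof}

\begin{example}\label{ex:quadric}
The products $x_iy_j$, for $i,j\in\{1,2\}$, parametrise the cone $Y$ of singular $2\times2$ matrices. The limits $K$ which occur above consist of a line in $\bC^2\times\{0\}$ and a line in $\{0\}\times\bC^2$. The smooth hypersurface $x_1+x_2^2=y_1+y_2^2$ contains no such line, so it yields a parametrisation $(\bC^3,0)\to(Y,0)$. No parametrisation of $Y$ is finite. Indeed, $Y$ contains two planes which meet only at $0$, and their preimages by a finite map would be two surfaces in $\bC^3$ with an isolated intersection point.
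\end{example}

\section{The exceptional fibre of an image}\label{s:fibre}

Let $(Y,0)\subset(\bC^p,0)$ be an irreducible germ of dimension $d\ge1$. By a \emph{resolution} we mean a projective bimeromorphic map $\pi:M\to Y$ from a manifold onto a small representative; it exists by Hironaka's theorem, see \cite{BM}. Thus $M$ is a closed submanifold of $\bP^N\times D$, for a ball $D\subset\bC^p$, and the \emph{exceptional fibre} $E:=\pi^{-1}(0)$ is an algebraic subset of $\bP^N$.

A \emph{rational curve} in $E$ is the image of a non-constant morphism $\bP^1\to E$. Two points of $E$ are \emph{chain equivalent} if they are equal, or lie on a connected finite union of rational curves in $E$. One calls $E$ \emph{rationally chain connected} if all its points are chain equivalent.

\begin{theorem}\label{t:main}
For a set germ $(Y,0)\subset(\bC^p,0)$ which contains the origin and is not reduced to it, the following are equivalent:
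\begin{enumerate}
\item $(Y,0)$ is the image of a map germ $(\bC^n,0)\to(\bC^p,0)$, for some $n$;
\item $(Y,0)$ is an irreducible analytic germ, and it has a parametrisation with source $(\bC^d,0)$, where $d=\dim Y$;
\item $(Y,0)$ is an irreducible analytic germ, and the exceptional fibre of some resolution is rationally chain connected;
\item $(Y,0)$ is an irreducible analytic germ, and the exceptional fibre of every resolution is rationally chain connected.
\end{enumerate}
\end{theorem}

We will prove a more precise statement, which also tells how much of an arbitrary germ can be reached from a smooth one. We say that $F:(\bC^n,0)\to(Y,0)$ \emph{covers} a subset $E_0\subset E$ if, for every neighbourhood $U$ of $0$, there is a neighbourhood $\Omega$ of $E_0$ in $M$ such that $\pi(\Omega)\subset F(U)$.

\begin{theorem}\label{t:cover}
Let $E_0\subset E$ be a non-empty algebraic subset. There exists a map germ $(\bC^n,0)\to(Y,0)$ which covers $E_0$ if and only if all the points of $E_0$ are chain equivalent in $E$.
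\end{theorem}

Since $\pi$ is proper and surjective, $F$ covers $E$ exactly when it is a parametrisation. So Theorem \ref{t:main} follows from Theorem \ref{t:cover} for $E_0=E$, together with Propositions \ref{p:analytic} and \ref{p:cut}.

\begin{proof}[Proof of the necessity in Theorem \ref{t:cover}]
Let $F$ cover $E_0$, and let $Y'\subset Y$ be a nowhere dense analytic set outside which $\pi$ is an isomorphism. Then $F$ does not take its values in $Y'$, so $\pi^{-1}\circ F$ is a meromorphic map. By Hironaka's theorem there is a finite composition $\sigma:\tilde X\to B_\e$ of blow-ups with smooth centres, and a holomorphic map $\phi:\tilde X\to M$, such that $\pi\circ\phi=F\circ\sigma$.

Let $e\in E_0$. There are points $x_j\to0$ with $F(x_j)\notin Y'$ and $\pi^{-1}(F(x_j))\to e$. Lifting them to $\tilde X$ and passing to a subsequence, we get $e\in\phi(\sigma^{-1}(0))$.

It is thus enough to see that $\sigma^{-1}(0)$ is rationally chain connected. This property passes from a compact analytic set to its preimage under a blow-up with smooth centre. Indeed, the fibres of the blow-up are projective spaces, and every map from $\bP^1$ lifts. For a curve which is not contained in the centre we take the strict transform, and otherwise we take a section of a projective bundle over $\bP^1$.
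\end{proof}

\section{Deformations of arcs, and how to glue them}\label{s:glue}

\subsection{The cone over the resolution}\label{ss:cone}
Let $r:=N+1+p$. We write the points of $\bC^r=\bC^{N+1}\times\bC^p$ as $u=(w,y)$, and we let scalars act by $\lambda\cdot(w,y):=(\lambda w,y)$. ``Homogeneous'' refers to this action. Consider the analytic set
\[
W:=\{(w,y)\in\bC^{N+1}\times Y \mid w=0 \text{ or } ([w],y)\in M\}.
\]
It has pure dimension $d+1$. Its part $W^*:=W\cap\{w\ne0\}$ is smooth and is a $\bC^*$-bundle over $M$. A point $e\in E$ defines a line $\ell_e\subset\bC^{N+1}\times\{0\}$, which lies in $W$.

For a map germ $\Phi:(T,0)\to(\bC^r,0)$ we set
\[
L(\Phi):=\bigl\{e\in E \mid 0 \text{ is in the closure of } \Phi^{-1}(\ell_e\m\{0\})\bigr\}.
\]

\begin{definition}
A subset of $E$ is \emph{reachable} if it is contained in $L(\Phi)$ for some map germ $\Phi:(\bC^n,0)\to(W,0)$.
\end{definition}

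\begin{example}\label{ex:rational}
Every rational curve in $E$ is reachable. It is given by binary forms of the same degree without common zero, and these define the required map $(\bC^2,0)\to(W,0)$. Every point $e$ is reachable, by the inclusion of $\ell_e$.
\end{example}

Let $e\in E$ and $c:=r-d-1$. The ideal of $(W,0)$ is generated by homogeneous elements, and by coherence and homogeneity these generate the ideal of $W$ at all points of $\ell_e$. We may therefore choose $c$ of them, $f=(f_1,\dots,f_c)$, and a splitting of the coordinates $u=(u',u'')\in\bC^{d+1}\times\bC^c$, such that
\[
\Delta:=\det\frac{\partial f}{\partial u''}
\]
does not vanish on $\ell_e\m\{0\}$. The function $\Delta$ is homogeneous too. We say that $(f,\Delta)$ is \emph{adapted to} $e$. Near a point of $W$ where $\Delta\ne0$, the set $\{f=0\}$ is a manifold of dimension $d+1$ with coordinates $u'$, so it coincides with $W$. The identity principle then gives:

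\smallskip
\noindent
$(*)$ \emph{If a holomorphic map from a polydisc to $\{f=0\}$ takes some value in $W\m\{\Delta=0\}$, then it takes all its values in $W$.}
\smallskip

We use Tougeron's implicit function theorem \cite[Ch.~III]{To} in the following form.

\begin{lemma}\label{l:toug}
There is a map germ $S:(\bC^r\times\bC^{d+1}\times\bC^c,0)\to(\bC^r,0)$ such that
\[
S(u,0,0)=u,\qquad S(u,v,g)'=u'+\Delta(u)^2v,\qquad f(S(u,v,g))=f(u)-\Delta(u)^2g .
\]
The map $s(u,v):=S(u,v,0)$ sends $W\times\bC^{d+1}$ to $W$. If $u\in W$ and $\Delta(u)\ne0$, then $s(u,\cdot)$ is a local biholomorphism $(\bC^{d+1},0)\to(W,u)$.
\end{lemma}

\begin{proof}
Let $J:=\partial f/\partial u''$, and let $J^*$ be its adjugate matrix. By Taylor's formula,
\[
f(u'+\Delta^2v,\,u''+\Delta\eta)=f(u)+\Delta J\eta+\Delta^2R(u,v,\eta),
\]
where the components of $R$ lie in the ideal $(v)+(\eta)^2$. By the usual implicit function theorem, the equation $\eta+J^*(g+R(u,v,\eta))=0$ has a unique solution germ $\eta(u,v,g)$, and $\eta(u,0,0)=0$. We put $S:=(u'+\Delta^2v,\,u''+\Delta\eta)$. The three identities follow, using $JJ^*=\Delta\cdot\mathrm{Id}$.

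Let $u\in W$. If $\Delta(u)=0$ then $s(u,v)=u$. Otherwise $s(u,\cdot)$ takes its values in $W$ by $(*)$, and it is a local biholomorphism since $u'$ are coordinates on $W$ at $u$.
\end{proof}

We call $s$ a \emph{spray}, by analogy with \cite{Gr}. Sprays turn the lifting of lines into the covering of neighbourhoods.

\begin{proposition}\label{p:spray}
Every reachable subset of $E$ is covered by some map germ $(\bC^n,0)\to(Y,0)$.
\end{proposition}

\begin{proof}
Since $E$ is Noetherian, there are finitely many adapted pairs $(f^j,\Delta^j)$, $1\le j\le k$, such that on each $\ell_e\m\{0\}$ at least one $\Delta^j$ does not vanish. Let $s_j$ be their sprays. Given $\Phi:(\bC^n,0)\to(W,0)$, we define
\[
\Phi'(x,v_1,\dots,v_k):=s_k(\dots s_2(s_1(\Phi(x),v_1),v_2)\dots,v_k).
\]
Then $\Phi'(x,0)=\Phi(x)$, and $\Phi'$ is a submersion to $W^*$ at $(x,0)$ whenever $\Phi(x)\in\ell_e\m\{0\}$ for some $e$. If $e\in L(\Phi)$, every neighbourhood $U$ of the origin contains such a point $(x,0)$. Hence the image of $\Phi'(U)\cap W^*$ in $M$ contains a neighbourhood of $e$. Therefore the $y$-component of $\Phi'$ covers $L(\Phi)$.
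\end{proof}

\subsection{Approximate deformations of a multiple line}
We fix $e_0\in E$, a point $u_0\in\ell_{e_0}\m\{0\}$, and a pair $(f,\Delta)$ adapted to $e_0$. For $a\ge1$ let
\[
\gamma_a(x):=x^a\cdot u_0,\qquad \kappa:=a\deg\Delta .
\]
Then $\Delta\circ\gamma_a$ is a non-zero multiple of $x^\kappa$. By curve selection, $e_0\in L(\Phi)$ if and only if $\Phi\circ\alpha=\gamma_a$ for some arc $\alpha$ through the origin and some $a$. One may then replace $a$ by any of its multiples.

\begin{definition}
An \emph{approximate deformation} of $\gamma_a$ over a germ $(T,0)$ is a map germ $\Psi:(T\times\bC,0)\to(\bC^r,0)$ such that $\Psi(0,x)=\gamma_a(x)$, and such that $f\circ\Psi$ is divisible by $x\,(\Delta\circ\Psi)^2$. We write $\Psi^0:=\Psi(\cdot,0):(T,0)\to(\bC^r,0)$.
\end{definition}

By the preparation theorem, $\Delta\circ\Psi$ is a unit times a Weierstrass polynomial $q$ of degree $\kappa$ in $x$. So the condition says that $xq^2$ divides $f\circ\Psi$. It holds trivially if $\Psi$ takes its values in $W$. The point of the definition is that one finite dimensional family accounts for all approximate deformations, as in \cite{Dr}.

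\begin{lemma}\label{l:univ}
For every $a$ there is an approximate deformation $\Psi_a$ of $\gamma_a$, over some germ $(T_a,0)$, such that $L(\Psi^0)\subset L(\Psi_a^0)$ for all approximate deformations $\Psi$ of $\gamma_a$.
\end{lemma}

\begin{proof}
Let $\cP$ be the space of $\bC^r$-valued polynomials in $x$ of degree $\le2\kappa$. Put $\Psi_a(\tau,x):=\gamma_a(x)+\tau(x)$ for $\tau\in\cP$, and let $q_a(\tau,x)$ be the Weierstrass polynomial of $\Delta\circ\Psi_a$. We define $(T_a,0)\subset(\cP,0)$ by the vanishing of the remainder of $f\circ\Psi_a$ upon division by $xq_a^2$.

Let $\Psi$ be an approximate deformation over $T$, with Weierstrass polynomial $q$. The remainder of $\Psi-\gamma_a$ upon division by $xq^2$ is a map germ $\tau:(T,0)\to(\cP,0)$, and
\[
\Psi_a(\tau(t),x)\equiv\Psi(t,x)\pmod{xq^2}.
\]
It follows that $q$ divides $q_a(\tau(t),x)$, so these two monic polynomials of degree $\kappa$ are equal. It also follows that $xq^2$ divides $f(\Psi_a(\tau(t),x))$. Thus $\tau$ takes its values in $T_a$. Setting $x=0$ gives $\Psi^0=\Psi_a^0\circ\tau$, whence the inclusion.
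\end{proof}

\subsection{The gluing}
Suppose that the deformations are indexed by the points of an arbitrary algebraic cone $Z$. We present $Z$ as a $\nu$-sheeted covering of $\bC^k$. Over a general point of $\bC^k$ we take a disc which passes $\nu$ times through the vertex of $\ell_{e_0}$, and we deform it near each passage as prescribed by the corresponding point of $Z$. The outcome is symmetric in the sheets, so it lives over the smooth space $\bC^k$.

\begin{proposition}\label{p:glue}
Let $Z$ be an affine algebraic cone of pure dimension $k\ge1$. Let $\Psi(b,v,x)$ be an approximate deformation of $\gamma_a$ over $(Z\times\bC^m,0)$ such that $\Psi(b,0,x)=\gamma_a(x)$ for all $b$. For $b\in Z$ near $0$, consider the map germ
\[
\psi_b:(\bC^m,0)\to(\bC^r,0),\qquad \psi_b(v):=\Psi(b,v,0).
\]
Then there exist a homogeneous polynomial $h$, which vanishes identically on no component of $Z$, and a map germ $\Phi:(\bC^{k+m+1},0)\to(W,0)$, such that:
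\begin{enumerate}
\item $e_0\in L(\Phi)$;
\item if $e\in L(\psi_{b})$ for points $b\in Z\m\{h=0\}$ arbitrarily close to $0$, then $e\in L(\Phi)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. The sheets.} We choose a finite linear projection $t:Z\to\bC^k$, of degree $\nu$, and a linear form $\theta$ which separates the points of its general fibre. Let $P(t,z)$ be the monic polynomial of degree $\nu$ in $z$ whose roots are the values of $\theta$ on the fibre over $t$. Its discriminant $\delta(t)$ is a non-zero homogeneous polynomial. We set
\[
\mu:=(2\kappa+1)^2,\qquad h:=\delta^\mu .
\]

Let $\tilde Z\subset Z^\nu$ be the closure of the set of all orderings $(b_1,\dots,b_\nu)$ of the fibres over $\{\delta\ne0\}$. It is a cone, finite over $\bC^k$, and the symmetric group acts on it. By Riemann's extension theorem, the invariant function germs on $(\tilde Z\times\bC^{m+1},0)$ come from $(\bC^{k+m+1},0)$.

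We work in $\cR\{z\}$, where $\cR:=\cO_{\tilde Z\times\bC^m,0}$. Note that $\delta$ is not a zero divisor. Put $\zeta_i:=\theta(b_i)$, so that $P=\prod_i(z-\zeta_i)$, and put $P_i:=P/(z-\zeta_i)$. With $q(b,v,x)$ the Weierstrass polynomial of $\Delta\circ\Psi$, we define
\begin{gather*}
\Gamma:=P^a\cdot u_0,\qquad \Psi_i:=P_i^a\cdot\Psi(b_i,hv,z-\zeta_i),\\
q_i:=q(b_i,hv,z-\zeta_i),\qquad D_i:=(z-\zeta_i)q_i^2 .
\end{gather*}
The $q_i$ and the $D_i$ are Weierstrass polynomials in $z$. Since $f$ and $\Delta$ are homogeneous,
\begin{equation}\label{eq:div}
q_i \text{ divides } \Delta\circ\Psi_i,\qquad D_i \text{ divides } f\circ\Psi_i .
\end{equation}
Let $I:=(hv_1,\dots,hv_m)$. The hypothesis $\Psi(b,0,x)=\gamma_a(x)$ gives
\begin{equation}\label{eq:cong}
\Psi_i\equiv\Gamma,\qquad D_i\equiv(z-\zeta_i)^{2\kappa+1}\pmod I .
\end{equation}

\smallskip
\emph{Step 2. Interpolation.} Let $D_i':=\prod_{j\ne i}D_j$, and let $\rho_i\in\cR$ be the resultant of $D_i$ and $D_i'$. We have $\rho_i=A_iD_i+B_iD_i'$, where $A_i,B_i\in\cR[z]$ are given by universal formulas in the coefficients of $D_i$ and $D_i'$. By \eqref{eq:cong},
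\[
\rho_i\equiv\prod_{j\ne i}(\zeta_i-\zeta_j)^\mu\pmod I .
\]
This product divides $h$. Hence $\rho_i$ is equal to this product times a unit, and so $\rho_i$ divides $h$. By \eqref{eq:cong} again, $(\Psi_i-\Gamma)/\rho_i$ is holomorphic and vanishes on $\{v=0\}$. We define
\[
\Phi_0:=\Gamma+\sum_{i=1}^\nu B_iD_i'\,\frac{\Psi_i-\Gamma}{\rho_i},
\]
where the sum and the products are the ordinary vector space operations of $\bC^r$. As $B_iD_i'=\rho_i-A_iD_i$, and as $D_i$ divides $D_j'$ for $j\ne i$, we obtain
\begin{equation}\label{eq:interp}
\Phi_0\equiv\Psi_i\pmod{D_i}\ \text{ for all } i,\qquad \Phi_0=\Gamma\ \text{ on }\{v=0\}.
\end{equation}

Let $Q:=\prod_iq_i$, so that $\prod_iD_i=PQ^2$. By \eqref{eq:div} and \eqref{eq:interp}, each $q_i$ divides $\Delta\circ\Phi_0$, and each $D_i$ divides $f\circ\Phi_0$. On the dense set where $\delta\ne0$ the resultants $\rho_i$ do not vanish, so the $D_i$ have pairwise disjoint sets of roots. The remainders of the Weierstrass divisions of $\Delta\circ\Phi_0$ by $Q$, and of $f\circ\Phi_0$ by $PQ^2$, vanish on this set. Hence they are zero.

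The germs $\Phi_0$, $Q$ and the two quotients are invariant under the symmetric group. From now on we regard them as germs in $(t,v,z)\in\bC^{k+m+1}$.

\smallskip
\emph{Step 3. Correction.} For $t=0$ and $v=0$ we have $\Phi_0=z^{a\nu}\cdot u_0$. There $\Delta\circ\Phi_0$ has order $\kappa\nu$ in $z$, which is the degree of $Q$. So $\Delta\circ\Phi_0$ is a unit times $Q$, and we may write
\[
f\circ\Phi_0=(\Delta\circ\Phi_0)^2g,
\]
with $g$ holomorphic and divisible by $P$. In particular $g(0)=0$. Moreover $g$ vanishes on $\{v=0\}$, since $f\circ\Gamma=0$ and $\Delta\circ\Gamma\not\equiv0$. With $S$ as in Lemma \ref{l:toug}, we set
\[
\Phi:=S(\Phi_0,0,g).
\]
Then $f\circ\Phi=0$, and $\Phi=\Phi_0$ on $\{P=0\}\cup\{v=0\}$.

On $\{v=0\}$ we get $\Phi=P^a\cdot u_0$. This proves (a), and it shows by $(*)$ that $\Phi$ takes its values in $W$.

Finally let $b\in Z$ be close to $0$, with $h(b)\ne0$. Evaluating \eqref{eq:interp} at $z=\zeta_i$, at a point of $\tilde Z$ with $b_i=b$, we find
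\[
\Phi\bigl(t(b),v,\theta(b)\bigr)=\lambda\cdot\psi_b\bigl(h(b)v\bigr),\qquad
\lambda:=\Bigl(\frac{\partial P}{\partial z}\bigl(t(b),\theta(b)\bigr)\Bigr)^a\ne0 .
\]
So if $e\in L(\psi_b)$, the point $(t(b),0,\theta(b))$ is in the closure of $\Phi^{-1}(\ell_e\m\{0\})$. Letting $b$ tend to $0$ proves (b).
\end{proof}

\section{Rational chains and the existence of parametrisations}\label{s:exist}

We apply Proposition \ref{p:glue} twice. The first time, $Z$ is a pair of lines.

\begin{lemma}\label{l:join}
The union of two reachable sets with a common point is reachable.
\end{lemma}

\begin{proof}
Let $\Phi_i:(\bC^{n_i},0)\to(W,0)$, for $i=1,2$, and take $e_0\in L(\Phi_1)\cap L(\Phi_2)$ as the base point. There are arcs $\alpha_i$ with $\Phi_i\circ\alpha_i=\gamma_a$, for a common $a$. Let $Z:=\{b_1b_2=0\}\subset\bC^2$. For $v=(v_1,v_2)\in\bC^{n_1+n_2}$ we put
\[
\Psi(b,v,x):=\Phi_1(\alpha_1(x)+b_1v_1)+\Phi_2(\alpha_2(x)+b_2v_2)-\gamma_a(x).
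\]
On the $b_i$-axis this is $\Phi_i(\alpha_i(x)+b_iv_i)$. Thus $\Psi$ takes its values in $W$, and $L(\psi_b)=L(\Phi_i)$ for every $b\ne0$ on this axis. Proposition \ref{p:glue} gives $\Phi$ with $L(\Phi)\supset L(\Phi_1)\cup L(\Phi_2)$.
\end{proof}

The second application passes from single points to subvarieties.

\begin{proposition}\label{p:generic}
Let $e_0\in E$, and let $E'\subset E$ be an irreducible algebraic subset whose points are all chain equivalent to $e_0$. Then there is a dense Zariski open subset $O\subset E'$ such that $O\cup\{e_0\}$ is reachable.
\end{proposition}

\begin{proof}
\emph{Step 1. A uniform ramification order.} Let $e\in E'$. By Example \ref{ex:rational} and Lemma \ref{l:join}, there is a map $\Phi:(\bC^n,0)\to(W,0)$ with $e_0,e\in L(\Phi)$. Choose an arc $\alpha$ with $\Phi\circ\alpha=\gamma_a$, for some $a$. Then $\Psi(v,x):=\Phi(\alpha(x)+v)$ is an approximate deformation of $\gamma_a$ with $\Psi^0=\Phi$. So $e\in L(\Psi_a^0)$, by Lemma \ref{l:univ}.

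Thus $E'\subset\bigcup_aL(\Psi_a^0)$. Since $E'$ is not a countable union of proper subvarieties, we may fix $a$ such that $L(\Psi^0_a)\cap E'$ is Zariski dense in $E'$.

Let $\hat E':=\bigcup_{e\in E'}\ell_e$. The germ $(\Psi_a^0)^{-1}(\hat E')\subset T_a$ has finitely many irreducible components. For one of them, say $(T,0)$, the restriction
\[
G:=\Psi^0_{a|T}:(T,0)\to(\hat E',0)
\]
is such that $L(G)$ is Zariski dense in $E'$. In particular $G\not\equiv0$.

\smallskip
\emph{Step 2. A projective parameter variety.} Let $\sigma:\tilde T\to T$ be a resolution which makes principal both the maximal ideal of $(T,0)$ and the ideal generated by the components of $G$. Then $\sigma^{-1}(0)\subset(G\circ\sigma)^{-1}(0)$ are divisors, and the projectivisation of $G\circ\sigma$ extends to a holomorphic map $\tilde G:\tilde T\to E'$.

Since $\sigma$ is proper, the algebraic set $\tilde G(\sigma^{-1}(0))$ contains $L(G)$, so it equals $E'$. We choose an irreducible component $B$ of the projective set $\sigma^{-1}(0)$ with $\tilde G(B)=E'$. There is a dense Zariski open set $B^\circ\subset B$ near whose points $B$ is smooth, $B$ coincides with $(G\circ\sigma)^{-1}(0)$, and $\tilde G_{|B}$ is a submersion to the smooth part of $E'$.

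Let $\beta\in B^\circ$ and $e=\tilde G(\beta)$. The fibre $\tilde G^{-1}(e)$ is smooth at $\beta$ and transverse to the divisor $B$. Its points outside $B$ are sent by $G\circ\sigma$ to $\ell_e\m\{0\}$. Therefore:
\begin{equation}\label{eq:beta}
\beta \text{ is in the closure of } (G\circ\sigma)^{-1}(\ell_e\m\{0\}).
\end{equation}

\smallskip
\emph{Step 3. Gluing over the cone on $B$.} We apply \S\ref{ss:cone} to the resolution $\sigma:\tilde T\to T$ in place of $\pi:M\to Y$. This gives a cone $W'$ over $\tilde T$ with a projection $\mathrm{pr}:W'\to T$. It contains the affine cone $Z$ over $B$, and $\mathrm{pr}(Z)=\{0\}$. Let $(f',\Delta')$ be a pair for $W'$ adapted to some point of $B$, and let $s':(W'\times\bC^m,0)\to(W',0)$ be its spray. We define
\[
\tau:(Z\times\bC^m,0)\to(T,0),\qquad \tau(b,v):=\mathrm{pr}(s'(b,v)).
\]
Since $\tau(b,0)=0$, the approximate deformation $\Psi(b,v,x):=\Psi_a(\tau(b,v),x)$ satisfies the hypothesis of Proposition \ref{p:glue}. Let $h$ and $\Phi$ be given by that proposition.

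Consider the dense Zariski open set $B^{\circ\circ}:=B^\circ\m\{h\Delta'=0\}$. Let $\beta\in B^{\circ\circ}$, and let $b\in Z$ be any small non-zero vector on the line defined by $\beta$. By Lemma \ref{l:toug}, the germ $\tau(b,\cdot)$ is a submersion $(\bC^m,0)\to(\tilde T,\beta)$ followed by $\sigma$. As $\psi_b=G\circ\tau(b,\cdot)$, property \eqref{eq:beta} shows that $\tilde G(\beta)\in L(\psi_b)$. Hence $\tilde G(\beta)\in L(\Phi)$, by Proposition \ref{p:glue}(b).

We have shown that $L(\Phi)$ contains $e_0$ and $\tilde G(B^{\circ\circ})$. By Chevalley's theorem, the latter set contains a dense Zariski open subset of $E'$.
\end{proof}

\subsection{End of the proof of Theorem \ref{t:cover}}
Suppose that all the points of $E_0$ are chain equivalent, and fix $e_0\in E_0$. We show by Noetherian induction that $E'\cup\{e_0\}$ is reachable for every algebraic subset $E'\subset E_0$.

For $E'=\emptyset$ this is contained in Example \ref{ex:rational}. If $E'$ is reducible, we apply the induction hypothesis to its components and use Lemma \ref{l:join}. If $E'$ is irreducible, let $O$ be as in Proposition \ref{p:generic}. The sets $O\cup\{e_0\}$ and $(E'\m O)\cup\{e_0\}$ are both reachable, and Lemma \ref{l:join} applies again.

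Thus $E_0$ is reachable, and Proposition \ref{p:spray} provides a map germ which covers it. This proves Theorem \ref{t:cover}, and with it Theorem \ref{t:main}. \qed

\subsection{Klt singularities and cones}\label{ss:cor}
A connected projective curve is rationally chain connected exactly when all its components are rational. So for $d=2$, Theorem \ref{t:main} gives back the characterisation of \cite{CJ}.

In higher dimensions, Hacon and McKernan \cite{HM} proved that if $(Y,\Theta)$ is a Kawamata log terminal (klt) pair, then the fibres of any resolution of the variety $Y$ are rationally chain connected. Since normal germs are irreducible, we obtain:

\begin{corollary}\label{c:klt}
Let $Y$ be a complex algebraic variety of dimension $d\ge1$ such that $(Y,\Theta)$ is klt for some boundary $\Theta$. For every $y\in Y$, the germ $(Y,y)$ is the image of a holomorphic map germ defined on $(\bC^d,0)$. In particular this holds for all terminal and canonical singularities. \qed
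\end{corollary}

The blow-up of the vertex resolves the cone over a projective manifold $V$, with exceptional fibre $V$. For such a manifold, rational chain connectedness is equivalent to rational connectedness \cite{KMM1}. Theorem \ref{t:main} therefore yields a local analytic characterisation of this property.

\begin{corollary}\label{c:cone}
A connected submanifold $V\subset\bP^N$ is rationally connected if and only if the germ at the vertex of its affine cone is the image of a holomorphic map germ $(\bC^{\dim V+1},0)\to(\bC^{N+1},0)$. \qed
\end{corollary}

\begin{example}
Let $d\ge2$. The hypersurface germ $\{x_0^k+\dots+x_d^k=0\}$ is the image of a smooth germ if and only if $k\le d$, and the same holds for the cone over any smooth hypersurface of degree $k$ in $\bP^d$. Indeed, for $k\le d$ the hypersurface is a Fano manifold, hence rationally connected \cite{Ca,KMM2}. For $k>d$ it carries a non-zero holomorphic form of top degree.
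\end{example}

\begin{example}
Every rational surface singularity is an image. This fails in dimension three: the normal cone over an Enriques surface is a rational singularity, but an Enriques surface is not rationally connected.
\end{example}

Finally, images of smooth germs are images of everything else.

\begin{corollary}
Let $(Y,0)$ be an irreducible germ of dimension $d\ge1$ with rationally chain connected exceptional fibre. For every analytic germ $(X,0)$ of dimension $\ge d$ there is a map germ $(X,0)\to(Y,0)$ which sends every neighbourhood of $0$ onto a neighbourhood of $0$.
\end{corollary}

\begin{proof}
A finite projection $(X,0)\to(\bC^{\dim X},0)$ has this property. We compose it with a linear projection onto $\bC^d$, and then with the parametrisation of Theorem \ref{t:main}(b).
\end{proof}

\end{document}
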